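# A short proof of the Kahn–Labourie–Mozes surface subgroup theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kahn, Labourie and Mozes proved that a uniform lattice in a semisimple Lie group satisfying a flip assumption contains Anosov surface subgroups whose limit maps are arbitrarily close to circles. We give a short proof whose only deep input is exponential mixing. There are two main simplifications. The model pants come from long pants decompositions of one fixed surface, and pants are matched by a time change of a measure-preserving flow. The proof also removes the hypothesis that the $\mathfrak{sl}_2$-triple has compact centralizer.

## 1. Introduction

### 1.1 The theorem

Let $G$ be a connected, centre-free semisimple Lie group without compact factors. Let $(a,e_+,e_-)$ be an even $\mathfrak{sl}_2$-triple in $\mathfrak g$. Thus $[a,e_\pm]=\pm2e_\pm$, $[e_+,e_-]=a$, and $\mathfrak g=\bigoplus_{k\in\mathbb Z}\mathfrak g_{2k}$ is the eigenspace decomposition of $\operatorname{ad}a$. The triple generates a subgroup $H\cong \mathrm{PSL}_2(\mathbb R)$. Let $L$ be the centralizer of $a$, let $P$ be the normalizer of $\bigoplus_{k\ge0}\mathfrak g_{2k}$, and put $\mathbf F=G/P$.

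**Flip assumption.** There is an involution $J$ in the centre of $L$, with $\operatorname{Ad}(J)e_\pm=-e_\pm$, which lies in a compact connected normal subgroup $M$ of $L$.

This is the assumption in the introduction of [KLM]. It covers both variants defined in §2.1 of that paper, where evenness is part of the definition. For their "flip assumption", take for $M$ the maximal compact torus in the centre of $L$. For their "regular flip assumption", take the identity component of the compact factor of $L$.

The group $\hat H=H\cup HJ\cong\mathrm{PGL}_2(\mathbb R)$ acts on $\mathbb{RP}^1$. The *standard circle* $\xi_0(h\infty)=hP$ is an $\hat H$-equivariant map $\mathbb{RP}^1\to\mathbf F$. Fix a Riemannian metric $d$ on $\mathbf F$. A map $\xi:\mathbb{RP}^1\to\mathbf F$ is **$\zeta$-Sullivan** if for every $h\in\hat H$ there is $g\in G$ with
$$d\big(g^{-1}\xi(hy),\,\xi_0(y)\big)\le\zeta\qquad\text{for all }y\in\mathbb{RP}^1 .$$
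In the language of [KLM], $h(0,\infty,1)$ is an arbitrary triple of distinct points and $g$ is a compatible tripod. Its circle map is $g\xi_0h^{-1}$ and its metric is $d(g^{-1}\cdot,g^{-1}\cdot)$.

Let $\Lambda<H$ be a uniform lattice. A representation $\rho:\Lambda\to G$ is **$P$-Anosov with limit map** $\xi:\mathbb{RP}^1\to\mathbf F$ [La, GW] if:

- $\xi$ is continuous and $\rho$-equivariant, and sends distinct points to transverse flags;
- for some (hence any) continuous $\Lambda$-invariant family of norms $\|\cdot\|_h$ on $T_{\xi(h\infty)}\mathbf F$, $h\in H$, there are $C,c>0$ with $\|\cdot\|_h\le Ce^{-ct}\|\cdot\|_{ha_t}$ for all $t\ge0$.

Here $a_t=\exp(ta/2)$. Since $P$ is conjugate to its opposite, the condition at backward endpoints follows by reversing geodesics.

Fix once and for all a genus two surface $S=\Delta\backslash\mathbb H^2$, with $\Delta<H$: the double of the hyperbolic pair of pants whose three boundary geodesics have length $1$.

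**Theorem 1.** *Suppose that the flip assumption holds and that $a$ has a nonzero component in every simple factor of $\mathfrak g$. Let $\Gamma<G$ be a uniform lattice and let $\zeta>0$. Then there are a finite-index subgroup $\Lambda<\Delta$ and a faithful $P$-Anosov representation $\rho:\Lambda\to\Gamma$ whose limit map is $\zeta$-Sullivan.*

If the triple has compact centralizer, it centralizes no simple factor, so the hypothesis on $a$ holds. Hence Theorem 1 contains the main theorem of [KLM], their Theorem D. If $G$ is complex, take a principal triple, $J=\exp(i\pi a/2)$ and $M=\exp(i\mathbb Ra)$. This gives their Theorem A: every uniform lattice in $G$ contains a surface group.

### 1.2 Earlier work

Kahn and Marković [KM] treated $\mathrm{PSL}_2(\mathbb C)$. Hamenstädt [Ha] found surface subgroups in uniform lattices of all rank one groups except $\mathrm{SO}(2n,1)$. The theorem under the flip assumption, with compact centralizer, is due to Kahn, Labourie and Mozes [KLM], in a paper of 142 pages. Kassel's survey [Ka] explains these proofs, including an approach of Hamenstädt to the geometric step.

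Outside the flip assumption, Kahn and Rao [KR] treated $\mathrm{SO}(2n,1)$. Luo and Yu [LY] found Anosov surface subgroups in uniform lattices of $\mathrm{PSL}_n(\mathbb R)$, $n\ge4$, by folding and twisting. We do not reprove these two results. Nor do we need or reprove Theorems B and C of [KLM], on arbitrary Sullivan maps.

### 1.3 What is new

The main contribution is the proof. The statement is also somewhat stronger than in [KLM]: the centralizer may be noncompact, and $\Lambda$ lies in a Fuchsian group independent of $G$, $\Gamma$ and $\zeta$.

The proofs in [KM] and [KLM] have two hard parts, and we replace both.

1. **Injectivity.** Those proofs glue pants with a twist close to $1$ and analyse a family of model surfaces as the cuff length $\ell$ grows. We instead cut the *fixed* surface $S$ into pants with cuffs of length $\ell$, and accept whatever twists occur. A segment of bounded length then crosses the cuffs $O(\ell)$ times, simply because $S$ is fixed. So gluing errors of size $\ell^{-2}$ give a small perturbation of the inclusion $\Delta\to G$, and one contraction argument finishes the proof. This replaces the Morse lemma for quasi-tripods, the accessible points and the deformation argument of [KLM].

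2. **Matching.** Those proofs show that the feet of pants are evenly distributed in the Lévy–Prokhorov sense. We instead write down a flow that performs the desired twist and flip in time $1$ and nearly preserves the relevant measure. A slight time change preserves that measure exactly, and its time-one map is the matching. The flow need not be periodic, so no analysis of feet spaces or their tori is required.

Several ingredients are borrowed. From [KM] come pants made of two points and three connections, their weights, the use of mixing to forget one connection, and the use of each pair of pants with both orientations. Flipping inside the centralizer of a cuff comes from [Ha] and [KLM]. The viewpoint of perturbations, and the use of integer weights to produce them, follow Bowen [Bo]. He proved the analogue of the next theorem for free groups and raised the question for surface groups.

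Write $\Delta=\langle s_1,\dots,s_4\mid[s_1,s_2][s_3,s_4]\rangle$, and fix a left-invariant Riemannian metric $d$ on $G$.

**Theorem 2.** *Under the hypotheses of Theorem 1, for every $\eta>0$ there are a finite-index subgroup $\Lambda<\Delta$, a homomorphism $\rho:\Lambda\to\Gamma$ and a map $f:\Delta\to G$ such that*
$$f(\lambda\gamma)=\rho(\lambda)f(\gamma),\qquad d\big(f(\gamma s),f(\gamma)s\big)\le\eta$$
*for all $\lambda\in\Lambda$, $\gamma\in\Delta$ and $s\in\{s_1^{\pm1},\dots,s_4^{\pm1}\}$.*

Sections 2–6 prove Theorem 2, and Section 7 deduces Theorem 1.

## 2. Conventions and mixing

Let $X=\Gamma\backslash G$, with the quotient metric. Normalize Haar measure so that $X$ has mass $1$. Let $B_\varepsilon\subset G$ be the closed $\varepsilon$-ball about the identity. Since $X$ is compact, for small $\varepsilon$ the map $b\mapsto xb$ is injective on $B_\varepsilon$ for every $x\in X$. Right multiplication by elements of a compact subset of $G$ is uniformly Lipschitz on $G$ and on $X$.

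Implied constants depend only on the data fixed so far, and never on the parameters $\ell,R,\varepsilon,\eta$. For $b\in G$ we write $b=O(\varepsilon)$ if $d(b,1)=O(\varepsilon)$. For $x,y\in X$ we write $x\approx y$ if $d(x,y)=O(\varepsilon)$.

Put $\mathfrak n^\pm=\bigoplus_{\pm k>0}\mathfrak g_{2k}$ and $\mathfrak l=\mathfrak g_0$. Use a Euclidean norm on $\mathfrak g$ for which the $\mathfrak g_{2k}$ are orthogonal. Then $\operatorname{Ad}(a_{\mp t})$ has norm at most $e^{-t}$ on $\mathfrak n^\pm$ for $t\ge0$.

We use the following standard theorem, which is also an input to [KLM].

**Exponential mixing** ([KMa1, §2.4], [KMa2, §3]). *If $a$ has a nonzero component in every simple factor, there are $C,\kappa>0$ and $q\in\mathbb N$ such that, for smooth $\psi_1,\psi_2$ on $X$ and $t\ge0$,*
$$\Big|\int_X\psi_1(x)\psi_2(xa_t)\,dx-\int_X\psi_1\int_X\psi_2\Big|\le Ce^{-\kappa t}\|\psi_1\|_{C^q}\|\psi_2\|_{C^q}.$$

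Here is why this form holds for every uniform $\Gamma$, reducible or not. The references give exponential decay of matrix coefficients, in terms of Sobolev norms, for any unitary representation of a simple factor $G_i$ without almost invariant vectors. Now $L^2_0(X)$ is a Hilbert sum of irreducible representations $\pi_1\otimes\dots\otimes\pi_n$. Let $\lambda_1$ be the first positive Laplace eigenvalue of the compact locally symmetric orbifold of $\Gamma$. Each summand has a factor $\pi_i$ that is either nonspherical or has Laplace eigenvalue at least $\lambda_1/n$. Hence $L^2_0(X)$ is an orthogonal sum of $n$ subrepresentations, the $i$-th having no almost $G_i$-invariant vectors. On the $i$-th one, apply the decay estimate to the $G_i$-component of $a_t$. The other components preserve the $G_i$-Sobolev norms.

## 3. Four elementary lemmas

The first lemma is the classical time change of a flow.

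**Lemma 3.** *Let $\theta_t$ be a measurable flow on a space $Y$ preserving a finite measure $\nu$. Let $D:Y\to[1-\delta,1+\delta]$ be measurable, with $\delta\le\frac12$. Define $\sigma(z)$ by $\int_0^{\sigma(z)}D(\theta_tz)\,dt=1$. Then $|\sigma-1|\le2\delta$, and the map $Tz=\theta_{\sigma(z)}z$ preserves the measure $D\nu$.*

*Proof.* The bound on $\sigma$ is clear. Reparametrize the orbit of $z$ by $u(t)=\int_0^tD(\theta_sz)\,ds$. Then $D\,dt=du$, and $T$ becomes $u\mapsto u+1$. So for measurable $\psi$ with $|\psi|\le1$ and any $N>0$,
$$\Big|\int_0^N\big((\psi\circ T-\psi)D\big)(\theta_tz)\,dt\Big|\le2 .$$
Integrating over $z$ gives $N\,\big|\int(\psi\circ T-\psi)D\,d\nu\big|\le2\nu(Y)$. Let $N\to\infty$. ∎

The second is the unfolding used in the Selberg trace formula.

**Lemma 4.** *Let $\alpha:G\to G$ be a Borel map such that $\alpha(w)$ commutes with $w$ for all $w$. Then for every Borel function $\Psi\ge0$ on $X\times G$,*
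$$\int_X\sum_{w:\,xw=x}\Psi(x\alpha(w),w)\,dx=\int_X\sum_{w:\,xw=x}\Psi(x,w)\,dx .$$

*Proof.* Let $\Gamma_\gamma$ and $G_\gamma$ be the centralizers of $\gamma\in\Gamma$. Since $\Gamma$ is uniform, $\Gamma_\gamma$ is a uniform lattice in $G_\gamma$ [Ra, Chapter I]. So $G_\gamma$ is unimodular, and $G_\gamma\backslash G$ and $\Gamma_\gamma\backslash G_\gamma$ carry right-invariant measures.

The stabilizer of $\Gamma g$ is $g^{-1}\Gamma g$. Grouping the elements of $\Gamma$ into conjugacy classes, the right side equals
$$\sum_{[\gamma]}\int_{\Gamma_\gamma\backslash G}\Psi(\Gamma g,g^{-1}\gamma g)\,dg=\sum_{[\gamma]}\int_{G_\gamma\backslash G}\int_{\Gamma_\gamma\backslash G_\gamma}\Psi(\Gamma zg,g^{-1}\gamma g)\,dz\,dg .$$
The left side is the same expression with $z$ replaced by $zz_0$, where $z_0=g\,\alpha(g^{-1}\gamma g)\,g^{-1}\in G_\gamma$. This does not change the inner integral. ∎

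The third is a form of Anosov's closing lemma.

**Lemma 5.** *Let $R$ be large and $\varepsilon$ small. For $b_1,b_2\in B_\varepsilon$ there are $k_1,k_2\in G$ and $m_1,m_2\in L$, depending continuously on $(b_1,b_2)$, such that, with indices mod $2$,*
$$a_Rb_ik_{i+1}=k_ia_Rm_i,\qquad m_i=O(\varepsilon),\qquad a_{-t}k_ia_t=O(\varepsilon)\quad(0\le t\le R).$$

*Proof.* Let $E_\pm$ be the restriction of $\operatorname{Ad}(a_{\mp R})$ to $\mathfrak n^\pm$, so that $\|E_\pm\|\le e^{-R}$. We look for
$$k_i=\exp(V_i^++E_-V_i^-),\qquad m_i=\exp V_i^0,\qquad V_i^\pm\in\mathfrak n^\pm,\quad V_i^0\in\mathfrak l .$$
The equations become
$$b_i=\exp(E_+V_i^++V_i^-)\,\exp(V_i^0)\,\exp(-V_{i+1}^+-E_-V_{i+1}^-),\qquad i=1,2.$$
The right sides define a map $\mathfrak g^2\to G^2$ which sends $0$ to $(1,1)$ and depends smoothly on the linear maps $E_\pm$. For $E_\pm=0$ its derivative at $0$ is $V\mapsto(V_i^-+V_i^0-V_{i+1}^+)_{i=1,2}$, which is invertible. The inverse function theorem with parameters gives a solution $V=O(\varepsilon)$, smooth in $(b_1,b_2)$, with constants uniform for large $R$. Finally, for $0\le t\le R$,
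$$a_{-t}k_ia_t=\exp\big(\operatorname{Ad}(a_{-t})V_i^++\operatorname{Ad}(a_{R-t})V_i^-\big)=O(\varepsilon).\qquad ∎$$

The fourth is the only place where $M$ is used. Its proof is Hunt's argument for the conjugacy of maximal tori.

**Lemma 6.** *There is a bounded Borel map $j:\mathfrak l\to\mathfrak l$ with $\exp j(V)=J$ and $[j(V),V]=0$ for all $V$.*

*Proof.* Since $M$ is compact and connected, $J=\exp j_0$ for some $j_0\in\mathfrak m$. Since $J$ is central in $L$, every element of the compact set $\operatorname{Ad}(M)j_0$ has exponential $J$.

Let $j=j(V)$ maximize the Killing form $\langle j,V\rangle$ on this set. Taking the lexicographically least maximizer makes the choice Borel. For all $Z\in\mathfrak m$ we have $0=\langle[Z,j],V\rangle=\langle Z,[j,V]\rangle$. But $[j,V]\in\mathfrak m$ because $\mathfrak m$ is an ideal of $\mathfrak l$, and the Killing form is negative definite on $\mathfrak m$. So $[j,V]=0$. ∎

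## 4. Long pants in the fixed surface

**Lemma 7.** *For arbitrarily large $\ell$, the surface $S$ is the union of two pairs of pants $\Pi,\Pi'$ whose common boundary consists of three closed geodesics $c_0,c_1,c_2$, each of length $\ell$.*

*Proof.* Let $\gamma_0,\gamma_1,\gamma_2$ be the curves along which $S$ was doubled. The seams of a pair of pants are the common perpendiculars between its boundary components. The three seams double to disjoint simple closed curves $\delta_0,\delta_1,\delta_2$. Let $\phi$ be the product of the left Dehn twists about the $\delta_i$.

An orientation-preserving isometry of $S$ of order three permutes the $\gamma_i$ cyclically, and likewise the $\delta_i$. It commutes with $\phi$ up to isotopy. It therefore permutes the three geodesics isotopic to the curves $\phi^n(\gamma_i)$ cyclically. So these have a common length $\ell_n$, and they cut $S$ as required.

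The curve $\gamma_0$ crosses two of the $\delta_i$ once each and misses the third. Hence the algebraic intersection number of $\phi^n(\gamma_0)$ with $\gamma_0$ is $\pm2n$. The geodesics isotopic to $\phi^n(\gamma_0)$, $n\ge0$, are thus distinct, and $\ell_n\to\infty$. ∎

Fix such a decomposition with $\ell$ large. Call the $c_i$ *cuffs*, and put
$$R=\ell/2,\qquad\varepsilon=\ell^{-2}.$$

**Ribs and bands.** The seams cut $\Pi$ into two right-angled hexagons. Each has three alternate sides of length $R$, and so has the symmetry of an equilateral triangle. From the centre of each hexagon, drop perpendiculars to the midpoints of these three sides. Call these six segments *ribs*.

The ribs have length $O(1)$. Indeed, if $s$ is the length of a seam and $\varrho$ that of a rib, the trirectangle formulas [Bu, §2.3] give
$$\sinh(s/2)\sinh(R/2)=\cos(\pi/3),\qquad\cosh(s/2)=\cosh\varrho\,\sin(\pi/3).$$

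The ribs cut $\Pi$ into three closed convex polygons $\Pi_0,\Pi_1,\Pi_2$, which we call *bands*. Each contains one seam and has both centres as vertices. Number them so that $\Pi_i$ is disjoint from $c_i$. The other two bands then contain one half of $c_i$ each.

**Charts.** Identify $T^1\mathbb H^2$ with $H$. Right multiplication by $a_t$ is the geodesic flow, and right multiplication by $\mathrm{PSO}(2)$ rotates vectors. For a unit vector $z$ on a hyperbolic surface, with lift $\tilde z\in H$, the *segment from $z$ to $zh$* is the projection of the segment joining the base points of $\tilde z$ and $\tilde zh$.

A *chart* on a band is a map $\varphi(z)=p\tilde z$ from the unit vectors based in the band to $X$. Here $p\in X$, and $\tilde z$ is the lift of $z$ to a fixed lift of the band. Thus $\varphi(zh)=\varphi(z)h$ whenever the segment from $z$ to $zh$ stays in the band. A chart is determined by its value at one vector, and this value is arbitrary.

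Fix unit vectors $u,v$ at the two centres. There are $h_i\in H$ such that $\varphi(v)=\varphi(u)h_i$ for every chart $\varphi$ on $\Pi_i$.

We set up notation at $c_2$; the other cuffs are treated by permuting indices cyclically. Let $w_t=w_0a_t$, $t\in\mathbb R/\ell\mathbb Z$, be the unit tangent vectors of $c_2$. Choose the parameter so that $w_0$ is at the foot of the rib from $u$, and $w_t$ lies in $\Pi_0$ for $t\in[0,R]$ and in $\Pi_1$ for $t\in[R,2R]$. Moving along the two ribs, we have $w_0=ur$ and $w_R=vr'$, with $r,r'$ in a compact subset of $H$ independent of $\ell$. Therefore
$$h_0=r\,a_R\,r'^{-1},\qquad h_1=r\,a_{-R}\,r'^{-1}.\tag{1}$$

**The other pair of pants.** A hyperbolic pair of pants is determined by its boundary lengths, and has a reflection preserving each boundary component. So there is an orientation-reversing isometry $\iota:\Pi'\to\Pi$ taking each cuff to itself. We also write $\iota$ for its action on unit vectors. Since $\Pi$ and $\Pi'$ lie on opposite sides of $c_2$, the map $\iota$ preserves the direction of $c_2$. Thus
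$$\iota(w_{t+\tau})=w_t\quad\text{for some }\tau\in[0,\ell).$$
We need no further information about the twist $\tau$.

The bands of $\Pi'$ are the sets $\iota^{-1}\Pi_i$. Since $\iota$ reverses orientation, $\iota(zh)=\iota(z)\,JhJ$. So if $\varphi$ is a chart on $\Pi_i$, then $z\mapsto\varphi(\iota z)J$ is a chart on $\iota^{-1}\Pi_i$.

## 5. Pants in $X$ and their matching

Define the compact space of *pants in $X$* by
$$\Omega=\{(x,y,p_0,p_1,p_2)\in X^5:\ p_i\in xB_\varepsilon\text{ and }p_ih_i\in yB_\varepsilon\text{ for }i=0,1,2\}.$$
Each $\omega\in\Omega$ defines a map $\Phi_\omega:T^1\Pi\to X$. On $\Pi_i$ it is the chart sending $u$ to $p_i$, and where bands meet we use the smallest index.

These charts agree up to $O(\varepsilon)$ along the ribs. Indeed, a vector based on a rib from $u$ is $uh$ with $h$ bounded, and its images are $p_ih\approx xh$. The same holds at $v$, with $y$ in place of $x$.

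We say that $\omega$ **fits** $\omega'$ along $c_2$ if
$$\Phi_\omega(w_{t+\tau})\approx\Phi_{\omega'}(w_t)J\quad\text{for all }t,\tag{2}$$
and similarly for $c_0$ and $c_1$. After rotating vectors, (2) says that $\Phi_\omega(z)\approx\Phi_{\omega'}(\iota z)J$ for every unit vector $z$ based on the cuff.

Choose a smooth $\chi\ge0$ on $G$, supported in $B_\varepsilon$, with integral $1$ and $\|\chi\|_{C^q}=O(\varepsilon^{-q-\dim G})$. For $x\in X$ define $\chi_x(xb)=\chi(b)$ for $b\in B_\varepsilon$, and $\chi_x=0$ off $xB_\varepsilon$. Give $\Omega$ the measure
$$d\mu=\prod_{i=0}^2\chi_x(p_i)\,\chi_y(p_ih_i)\;dx\,dy\,dp_0\,dp_1\,dp_2 ,$$
and put $D_i(x,y)=\int_X\chi_x(p)\chi_y(ph_i)\,dp$. By (1) and its cyclic analogues, each $h_i$ is $a_R$ multiplied on both sides by bounded elements. So for large $\ell$, exponential mixing gives
$$|D_i(x,y)-1|=O\big(\varepsilon^{-2q-2\dim G}e^{-\kappa R}\big)\le\ell^{-3}.\tag{3}$$
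In particular $\mu$ is finite and nonzero.

**Proposition 8.** *For each cuff $c_i$ there is a measure $\mu_i$ on $\Omega\times\Omega$, with both marginals equal to $\mu$, such that $\omega$ fits $\omega'$ along $c_i$ for $\mu_i$-almost every $(\omega,\omega')$.*

*Proof.* We treat $c_2$.

*Step 1: forget the band that misses the cuff.* Let $Y$ be the space of quadruples $(x,y,p_0,p_1)$ satisfying the conditions in the definition of $\Omega$ for $i=0,1$. The image of $\mu$ in $Y$ is $D_2\nu$, where
$$d\nu=\prod_{i=0}^1\chi_x(p_i)\,\chi_y(p_ih_i)\;dx\,dy\,dp_0\,dp_1 .$$
Define $\beta=(\beta_1,\dots,\beta_4)\in B_\varepsilon^4$ by
$$p_0=x\beta_1,\qquad p_0h_0=y\beta_2,\qquad p_1h_1=y\beta_3,\qquad p_1=x\beta_4 .$$
This identifies $Y$ with the set of $(x,\beta)\in X\times B_\varepsilon^4$ such that $xW(\beta)=x$, where
$$W(\beta)=\beta_1h_0\beta_2^{-1}\beta_3h_1^{-1}\beta_4^{-1}.$$
Change variables from $p_1,y,p_0$ to $\beta_3,\beta_2,\beta_1$, in turn. Since $G$ is unimodular,
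$$\int_Y\psi\,d\nu=\int_{B_\varepsilon^3}\Big(\int_X\sum_{\beta_4:\,xW(\beta)=x}\psi(x,\beta)\prod_{n=1}^4\chi(\beta_n)\,dx\Big)\,d\beta_1\,d\beta_2\,d\beta_3 .$$
For fixed $\beta_1,\beta_2,\beta_3$, the map $\beta_4\mapsto W(\beta)$ is a homeomorphism of $G$. So Lemma 4 applies to the inner integral, and gives:

$(*)$ *If $\alpha:B_\varepsilon^4\to G$ is Borel and $\alpha(\beta)$ commutes with $W(\beta)$, then $(x,\beta)\mapsto(x\alpha(\beta),\beta)$ maps $Y$ to itself and preserves $\nu$.*

*Step 2: straighten the cuff.* Put $b_1=r'^{-1}\beta_2^{-1}\beta_3r'$ and $b_2=r^{-1}\beta_4^{-1}\beta_1r$. Both are $O(\varepsilon)$. By (1),
$$W(\beta)=(\beta_1r)\,a_Rb_1a_Rb_2\,(\beta_1r)^{-1}.$$
Apply Lemma 5, and set $k=\beta_1rk_1$ and $m=m_1m_2$. These depend only on $\beta$. We have $m\in L$, $m=O(\varepsilon)$, and
$$W(\beta)=k\,a_\ell m\,k^{-1}.\tag{4}$$
We claim that every $\omega\in\Omega$ lying over $(x,\beta)$ satisfies
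$$\Phi_\omega(w_t)\approx xka_t\qquad(0\le t\le2\ell).\tag{5}$$

Let $0\le t\le R$. The chart on $\Pi_0$ sends $w_t$ to $x\beta_1ra_t$, and the chart on $\Pi_1$ sends $w_{R+t}$ to $x\beta_1ra_Rb_1a_t$. On the other hand,
$$xka_t=x\beta_1ra_t\cdot(a_{-t}k_1a_t),\qquad xka_{R+t}=x\beta_1ra_Rb_1a_t\cdot(a_{-t}k_2a_t)m_1^{-1}.$$
The factors after the dots are $O(\varepsilon)$, which proves (5) on $[0,\ell]$. By (4) and $xW(\beta)=x$, we have $xka_{t+\ell}=xka_tm^{-1}$. This extends (5) to $[0,2\ell]$.

*Step 3: flow, and change time.* With $j$ as in Lemma 6, put
$$Z=Z(\beta)=\tfrac{\tau}{2}\,a+j(\log m)\in\mathfrak l .$$
Then $Z$ commutes with $a$ and with $\log m$. Moreover $\exp Z=a_\tau J$ and $\|Z\|=O(\ell)$. By (4), the elements $k\exp(tZ)k^{-1}$ commute with $W(\beta)$. So by $(*)$,
$$\theta_t(x,\beta)=\big(xk\exp(tZ)k^{-1},\ \beta\big)$$
is a measurable flow on $Y$ preserving $\nu$. By (3) and Lemma 3, there is a map $Tz=\theta_{\sigma(z)}z$ that preserves $D_2\nu$, with $|\sigma-1|\le2\ell^{-3}$.

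Let $T(x,\beta)=(x',\beta)$. Then $x'k=xka_\tau Jm'$, where $m'=\exp((\sigma-1)Z)$ lies in $L$ and is $O(\ell^{-3}\cdot\ell)=O(\varepsilon)$. Let $\omega$ and $\omega'$ be any pants lying over $(x,\beta)$ and $(x',\beta)$. For $0\le t\le\ell$, two uses of (5) give
$$\Phi_{\omega'}(w_t)\approx x'ka_t=xka_{t+\tau}Jm'\approx\Phi_\omega(w_{t+\tau})J .$$
Since $J^2=1$, this is (2). So $\omega$ fits $\omega'$.

To define $\mu_2$, choose $z\in Y$ according to $D_2\nu$. Then choose $\omega$ over $z$ and $\omega'$ over $Tz$ independently, each according to the conditional law of $\mu$. Both marginals are $\mu$, because $T$ preserves $D_2\nu$. ∎

## 6. Proof of Theorem 2

**Finitely many pants.** For fixed $\ell$, the maps $\omega\mapsto\Phi_\omega(z)$, $z\in T^1\Pi$, are equicontinuous. So we can partition $\Omega$ into finitely many Borel cells, on each of which all these maps vary by at most $\varepsilon$. Choose a representative in each cell.

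For cells $C,C'$, the numbers $n_C=\mu(C)$ and $n^i_{CC'}=\mu_i(C\times C')$ satisfy
$$\sum_{C'}n^i_{CC'}=n_C=\sum_{C'}n^i_{C'C}\qquad(i=0,1,2).$$
If $n^i_{CC'}>0$, then the representative of $C$ fits that of $C'$ along $c_i$, after increasing the constant in (2) by a fixed amount. The equations are homogeneous and linear with integer coefficients. So they have a solution in nonnegative integers with the same set of nonzero entries.

Using this solution, form a list $\omega_1,\dots,\omega_N$ in which the representative of $C$ occurs $n_C$ times. The integers $n^i_{CC'}$ give permutations $\pi_0,\pi_1,\pi_2$ of $\{1,\dots,N\}$ such that $\omega_n$ fits $\omega_{\pi_i(n)}$ along $c_i$ for all $n$ and $i$.

**The surface.** Take $N$ copies of $\Pi$ and $N$ copies of $\Pi'$. Glue the $n$-th copy of $\Pi$ to the $\pi_i(n)$-th copy of $\Pi'$ along $c_i$, exactly as in $S$. The result is a finite cover of $S$. Let $\Sigma=\Lambda\backslash\mathbb H^2$ be a component, with $\Lambda$ of finite index in $\Delta$.

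Define $\Phi:T^1\Sigma=\Lambda\backslash H\to X$ to be $\Phi_{\omega_n}$ on the $n$-th copy of $\Pi$, and $z\mapsto\Phi_{\omega_n}(\iota z)J$ on the interior of the $n$-th copy of $\Pi'$. Each band of $\Sigma$ thus carries a chart. Where bands meet, along ribs or cuffs, their charts agree up to $O(\varepsilon)$.

We claim that for $z\in\Lambda\backslash H$ and $s\in\{s_1,\dots,s_4\}$,
$$d\big(\Phi(zs),\Phi(z)s\big)=O(\ell\varepsilon)=O(1/\ell).\tag{6}$$

The segment from $z$ to $zs$ has length $O(1)$. Project it to $S$. The sides of the bands in $S$ consist of twelve ribs and twelve half-cuffs. Cut these sides into $O(\ell)$ arcs, and the segment into $O(1)$ arcs, all shorter than half the injectivity radius of the fixed surface $S$. Two such geodesic arcs have empty or connected intersection. Hence the segment splits into $O(\ell)$ pieces, each contained in one band, and the same is true in $\Sigma$.

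Along each piece, the chart commutes with right multiplication. Each change of chart makes an error $O(\varepsilon)$. Carrying this error to the end of the segment is right multiplication by one bounded element of $H$, so it remains $O(\varepsilon)$. The triangle inequality gives (6).

**The representation.** For $z\in\Lambda\backslash\Delta$ and $s\in\{s_1,\dots,s_4\}$, use (6) to choose $A(z,s)\in G$ with
$$\Phi(zs)=\Phi(z)A(z,s),\qquad d(A(z,s),s)=O(1/\ell).$$
Extend $A$ to the free group on the $s_i$ by the cocycle rule $A(z,\gamma\gamma')=A(z,\gamma)A(z\gamma,\gamma')$. Then $\Phi(z\gamma)=\Phi(z)A(z,\gamma)$ for all $\gamma$, and $d(A(z,s^{-1}),s^{-1})=O(1/\ell)$.

The element $A(z,[s_1,s_2][s_3,s_4])$ is $O(1/\ell)$ and fixes $\Phi(z)$. For large $\ell$ it is therefore the identity, for every $z$. So $A$ descends to a cocycle for $\Delta$.

Let $z_0\in\Lambda\backslash\Delta$ be the trivial coset, and write $\Phi(z_0)=\Gamma g_0$. Put
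$$f(\gamma)=g_0A(z_0,\gamma),\qquad\rho(\lambda)=g_0A(z_0,\lambda)g_0^{-1}.$$
For $\lambda\in\Lambda$ the element $A(z_0,\lambda)$ fixes $\Gamma g_0$, so $\rho(\lambda)\in\Gamma$. The cocycle rule shows that $\rho$ is a homomorphism and that $f(\lambda\gamma)=\rho(\lambda)f(\gamma)$. It also gives $f(\gamma)^{-1}f(\gamma s)=A(z_0\gamma,s)$. Taking $\ell$ large proves Theorem 2. ∎

## 7. Proof of Theorem 1

Take $\Lambda,\rho,f$ from Theorem 2, with $\eta$ small. We use the nested-set argument familiar from structural stability (compare [Su]). The constants in $O(\eta)$ below do not depend on $\Lambda$, $\rho$ or $f$.

**Extending $f$.** Let $Q_\infty=\{a_t\exp(t'e_+):|t|,|t'|\le1\}$. This set generates the stabilizer of $\infty$ in $H$, and $a_{-n}Q_\infty a_n\subset Q_\infty$ for $n\ge0$. Fix a compact neighbourhood $Q$ of the identity in $H$ containing $Q_\infty$ and $\mathrm{PSO}(2)$.

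Fix a relatively compact set $Q_0\ni1$ of representatives for $\Delta\backslash H$. Extend $f$ to $H$ by $f(\gamma b)=f(\gamma)b$ for $b\in Q_0$. Then $f$ is bounded on compact sets, $f(\lambda h)=\rho(\lambda)f(h)$, and
$$d\big(f(h)^{-1}f(hs),\,s\big)=O(\eta)\qquad(h\in H,\ s\in Q).\tag{7}$$
To see (7), write $h=\gamma b$ and $bs=\gamma'b'$ with $b,b'\in Q_0$. Then $\gamma'$ lies in a fixed finite subset of $\Delta$, so $f(\gamma)^{-1}f(\gamma\gamma')$ is within $O(\eta)$ of $\gamma'$. Now multiply by $b^{-1}$ on the left and by $b'$ on the right.

**The limit map.** Let $o=P\in\mathbf F$. Use the coordinates $\mathfrak n^-\ni V\mapsto\exp(V)o$, and let $U$ be the closed unit ball. In these coordinates $a_1$ is linear, of norm at most $1/e$. So for small $\eta$, by (7), every element $f(h)^{-1}f(ha_1)$ maps $U$ into $U$, has derivative of norm at most $\frac12$ on $U$, and moves $o$ by $O(\eta)$. Composing,
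$$f(h)^{-1}f(ha_n)\text{ maps }U\text{ into }U\text{ with derivative of norm at most }2^{-n}.\tag{8}$$

The compact sets $f(ha_n)U$, $n\ge0$, are therefore nested and shrink to a point $\Xi(h)$. Clearly $\Xi(ha_1)=\Xi(h)$ and $\Xi(\lambda h)=\rho(\lambda)\Xi(h)$. Summing a geometric series gives $d(f(h)^{-1}\Xi(h),o)=O(\eta)$. Applying this at $hs$ and using (7), we get
$$d\big(f(h)^{-1}\Xi(hs),\,so\big)=O(\eta)\qquad(h\in H,\ s\in Q).\tag{9}$$

If $s\in Q_\infty$, then $a_{-n}sa_n$ lies in $Q$ and fixes $o$. So by (9), for small $\eta$,
$$\Xi(hs)=\Xi(ha_n\cdot a_{-n}sa_n)\in f(ha_n)U\quad\text{for every }n\ge0 .$$
Thus $\Xi(hs)=\Xi(h)$. Hence $\Xi(h)=\xi(h\infty)$ for a $\rho$-equivariant map $\xi:\mathbb{RP}^1\to\mathbf F$. For fixed $n$, the same computation gives $\Xi(hs)\in f(ha_n)U$ for all $s\in H$ close enough to $1$. So $\xi$ is continuous.

**The Sullivan property.** Letting $s$ range over $\mathrm{PSO}(2)$ in (9) gives
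$$d\big(f(h)^{-1}\xi(hy),\,\xi_0(y)\big)=O(\eta)\qquad(h\in H,\ y\in\mathbb{RP}^1).\tag{10}$$
For small $\eta$ this is the $\zeta$-Sullivan condition at $h$, with $g=f(h)$. The condition at $hJ$ follows with $g=f(h)J$, because $\xi_0$ is $J$-equivariant and $J$ is Lipschitz on $\mathbf F$.

**The Anosov property.** Any two distinct points of $\mathbb{RP}^1$ are $h0$ and $h\infty$ for some $h\in H$. The flags $\xi_0(0)$ and $\xi_0(\infty)$ are transverse, and transversality is an open $G$-invariant condition. So for small $\eta$, (10) shows that $\xi(h0)$ and $\xi(h\infty)$ are transverse.

For $\mathbf v\in T_{\xi(h\infty)}\mathbf F$, let $|\mathbf v|_h$ be the Euclidean norm of $f(h)^{-1}\mathbf v$ in the coordinates on $U$. By (8),
$$|\mathbf v|_h\le2^{-n}|\mathbf v|_{ha_n}.$$
This family of norms is $\Lambda$-invariant. Since $f$ is locally bounded and $\Lambda\backslash H$ is compact, it is uniformly equivalent to any continuous $\Lambda$-invariant family $\|\cdot\|_h$. This gives the Anosov inequality at integer times, and compactness extends it to all $t\ge0$. So $\rho$ is $P$-Anosov with limit map $\xi$.

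**Faithfulness.** Every $\lambda\ne1$ in $\Lambda$ is hyperbolic, so $\lambda h=ha_t$ for some $h\in H$ and $t>0$. If $\rho(\lambda)=1$, invariance gives $\|\cdot\|_{ha_{nt}}=\|\cdot\|_h$ for all $n$, which contradicts the Anosov inequality. This proves Theorem 1. ∎
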